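\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Equiangular lines and second eigenvalues of polynomial multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N_\alpha(d)$ be the maximum number of lines in $\R^d$ with common angle $\arccos\alpha$, and let $\lambda=(1-\alpha)/(2\alpha)$. The excess $N_\alpha(d)-d$ is bounded unless $\lambda$ is a totally real algebraic integer which is the largest of its conjugates. Jiang, Tidor, Yao, Zhang and Zhao asked for its rate of growth when it is not linear. We prove that for such $\lambda$ the excess is at least a power of $d$ whenever the conjugates have absolute value at most $c\lambda^{3/2}$. This range is best possible up to the absolute constant $c$.
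\end{abstract}

\section{Introduction}

The maximum number of equiangular lines with a given angle is governed by an extremal problem about the two largest eigenvalues of a graph. Here we determine, up to a constant factor in the threshold, for which angles this number exceeds the dimension by an unbounded amount, and we show that below the threshold the excess is at least polynomial.

Graphs are finite and simple unless we call them multigraphs, and $\lambda_1(G)\ge\lambda_2(G)\ge\cdots$ are the adjacency eigenvalues of $G$. For $0<\alpha<1$, let $N_\alpha(d)$ be the maximum number of lines through the origin of $\R^d$ with pairwise angle $\arccos\alpha$, and put
\[ \lambda=\frac{1-\alpha}{2\alpha}. \]
Let $k(\lambda)$ be the least order of a graph with spectral radius $\lambda$, or $\infty$ if there is none. Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} proved that $N_\alpha(d)=\lfloor k(d-1)/(k-1)\rfloor$ for large $d$ if $k=k(\lambda)$ is finite. If $k(\lambda)=\infty$, they proved that
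\[ d\le N_\alpha(d)\le d+O(d/\log\log d), \]
and they posed the problem of finding the growth rate of $N_\alpha(d)-d$.

Call $\lambda>0$ \textit{admissible} if it is a totally real algebraic integer and is the largest of its conjugates. In that case write $\mu$ for the largest absolute value of a conjugate, so that $\mu\ge\lambda$. If $\mu>\lambda$ then $k(\lambda)=\infty$, by the Perron--Frobenius theorem. Jiang and Polyanskii \cite{JP} showed that $N_\alpha(d)\le d+2$ when $\lambda$ is not admissible, and conjectured that $N_\alpha(d)=d+O(1)$ whenever $k(\lambda)=\infty$. Schildkraut \cite{Sch} disproved this by finding infinitely many such angles with excess $\Omega(\log\log d)$. To our knowledge no larger sublinear excess was known.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that the following hold whenever $\lambda=(1-\alpha)/(2\alpha)$ is admissible.
\begin{enumerate}
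\item[(i)] If $\mu\le c\lambda^{3/2}$, then $N_\alpha(d)\ge d+d^{\delta}$ for some $\delta=\delta(\alpha)>0$ and all large $d$.
\item[(ii)] If $\lambda<\mu\le\lambda^{3/2}$, then $N_\alpha(d)\le d+O_\alpha(d^{\,2-\log\mu/\log\lambda})$.
\item[(iii)] If $\mu>\lambda^{3/2}$, then $N_\alpha(d)=d+O_\alpha(1)$.
\end{enumerate}
\end{theorem}

Thus for $\lambda<\mu\le c\lambda^{3/2}$ the excess lies between $d^\delta$ and $d^{1-\delta}$ for some $\delta>0$. An example is $\lambda=t(\sqrt2-1)$ for any large integer $t$. We do not determine the exact exponent, and we give no new lower bound when $c\lambda^{3/2}<\mu\le\lambda^{3/2}$.

The main contribution is part (i). It comes from the next theorem, which addresses the question in \cite[Section 6]{JTYZZ} of how often a fixed number can occur as the second eigenvalue of a connected graph of bounded degree.

\begin{theorem}\label{graphs}
There is an absolute constant $c>0$ with the following property. If $\lambda$ is admissible and $\mu\le c\lambda^{3/2}$, then there are $\delta>0$ and $D<\lambda^2/4$ such that, for all large $n$, some connected $D$-regular graph on at most $n$ vertices has second eigenvalue exactly $\lambda$, with multiplicity at least $n^\delta$.
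\end{theorem}

The study of $N_\alpha(d)$ began with Lemmens and Seidel \cite{LS}; see also \cite{Bukh,BDKS}. Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} constructed graphs of bounded degree with second eigenvalue multiplicity of order $\sqrt{n/\log n}$, but the eigenvalue there varies with the graph. Estes \cite{Estes} showed that every totally real algebraic integer is an eigenvalue of some graph, with no control on its position in the spectrum.

One difficulty in bounding multiplicities is that the principal eigenvector of an irregular graph can be concentrated on a few vertices. Tait and Tobin \cite{TT}, proving a conjecture of Cioab\u{a} and Gregory \cite{CG} for large orders, showed that the \textit{principal ratio} of its largest to its smallest entry is maximized by a kite, that is, a clique with a pendant path. Kites also obstruct the extension to irregular graphs of the closed walk estimates of McKenzie, Rasmussen and Srivastava \cite{MRS}. Our results show that irregularity moves the threshold for unbounded multiplicity by at most a constant factor: the upper bounds allow any principal ratio, while the graphs in Theorem~\ref{graphs} have principal ratio $1$.

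Parts (ii) and (iii) are short, and we claim no novelty for their methods. Part (ii) is a trace estimate. The tensor argument behind part (iii) was used by Buhai, Hua, Steurer and V\'ari-Kakas \cite{BHSV}, and Djaljapayan, Liao and Yu \cite{DLY} recently applied an inequality of the same form to a conjugate eigenvalue in the setting of equiangular lines.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\one$ for the all-ones vector. A $D$-regular multigraph is a symmetric matrix of nonnegative integers with row sums $D$. The passage between lines and graphs is given by \cite[Theorem 2.1 and Lemma 3.1]{JTYZZ}.

\begin{lemma}\label{lines}
We have $N_\alpha(d)\ge N$ if and only if there is a graph on $N$ vertices whose adjacency matrix $A$ makes $\lambda I-A+\frac12\one\one^T$ positive semidefinite of rank at most $d$. When such a graph exists, one can be chosen with maximum degree bounded in terms of $\alpha$.
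\end{lemma}

Both upper bounds come from the following lemma.

\begin{lemma}\label{upper}
Fix $\Delta,\lambda,\mu>0$. Let $G$ have $n$ vertices, maximum degree at most $\Delta$, and at most one eigenvalue larger than $\lambda$. Let $m$ be the multiplicity of $-\mu$. If $\lambda>1$ and $\mu=\lambda^s$ with $1<s\le 3/2$, then $m=O(n^{2-s})$. If $\mu>\lambda^{3/2}$, then $m=O(1)$.
\end{lemma}
\begin{proof}
The closed neighborhood of a vertex of degree more than $\lambda^2$ has spectral radius more than $\lambda$. By interlacing, any two such vertices are within distance $3$. Deleting all of them changes $m$ by $O(1)$, so we may assume that $\rho=\lambda_1(G)\le\lambda^2$. For odd $k$ we have
\[ 0\le \operatorname{tr}A^k\le\lambda^{2k}+n\lambda^k-m\mu^k, \]
and the first claim follows by taking the least odd $k$ with $\lambda^k\ge n$.

For the second, let $u_v\in\R^m$ be the rows of a matrix whose columns are an orthonormal basis of the eigenspace. Put $W_v=u_vu_v^T/|u_v|$, with $W_v=0$ if $u_v=0$. In the Frobenius norm, $\sum_v\|W_v\|^2=m$. Also $\sum_v\langle M,W_v\rangle^2\le\sum_v|Mu_v|^2=\|M\|^2$ for every matrix $M$, so a unit principal eigenvector $x$ satisfies $\|\sum_vx_vW_v\|\le1$. Since $A\preceq\lambda I+\rho xx^T$, summing over ordered pairs of adjacent vertices gives
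\[ (\mu m)^2=\Big(\sum\langle u_v,u_w\rangle\Big)^2\le\sum|u_v||u_w|\cdot\sum\langle W_v,W_w\rangle\le\rho m(\lambda m+\rho). \]
Hence $m(\mu^2-\lambda^3)\le\lambda^4$.
\end{proof}

We need three results on interlacing families. Part (a) is \cite[Theorems 4.1 and 5.1]{MSS2}, and part (b) is from \cite[Section 3]{MSS4}. Part (c) is due to Hall, Puder and Sawin \cite{HPS}, and for $t=2$ to Marcus, Spielman and Srivastava \cite{MSS1}.

\begin{lemma}\label{mss}
\begin{enumerate}
\item[(a)] Let $v_i$ be finitely many independent random vectors of finite support, with $\sum_i\E v_iv_i^T=DI$ and $\E|v_i|^2\le\eta$. Then $\E\det(xI-\sum_iv_iv_i^T)>0$ for $x>(\sqrt D+\sqrt\eta)^2$.
\item[(b)] Let $M,M'$ be real symmetric matrices, and let $W$ be a uniformly random permutation matrix preserving each part of a given partition of the indices. The expected characteristic polynomial of $M'+WMW^T$ has real roots, and with positive probability $\lambda_1(M'+WMW^T)$ is at most its largest root.
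\item[(c)] Let $D\ge2$ and $t\ge1$. Every graph of maximum degree at most $D$ has a $t$-fold cover whose new eigenvalues are at most $2\sqrt{D-1}$. In particular, it has a signing with largest eigenvalue at most $2\sqrt{D-1}$.
\end{enumerate}
\end{lemma}

Our source of large multiplicity is the failure of the naive Ramanujan conjecture for unitary groups in three variables \cite{HoPS}. Fix a prime $p\equiv3\pmod4$, and put
\[ r=p^3+1,\qquad D=pr. \]
Let $H$ be the special unitary group over $\Q$ of the standard Hermitian form on $\Q(i)^3$. The Bruhat--Tits tree of $H(\Q_p)$ is bipartite. Its vertices of degree $r$ will be called \textit{points}, and its vertices of degree $p+1$ \textit{blocks}. The group $H(\Q_p)$ is transitive on points, with open stabilizers.

For $q\ge3$ prime to $p$, let $\Gamma(q)$ be the principal congruence subgroup of level $q$ in $H(\Z[1/p])$. It acts freely on the tree, with finite quotient. Let $X_q$ be the set of points of the quotient, and $I_q$ its point--block incidence matrix. Then
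\[ T_q=I_qI_q^T-rI \]
counts nonbacktracking walks of length two, and is a connected $D$-regular multigraph on $X_q$. Its eigenspace for $-r$ is $\Theta_q=\ker I_q^T$, the space of functions which sum to zero around every block.

\begin{lemma}\label{unitary}
Every eigenvalue of $T_q$ other than $D$ and $-r$ lies in $[p-1-2p^2,\ p-1+2p^2]$. Moreover, for each $p$ there is a $q$ with $\Theta_q\neq0$.
\end{lemma}

This is a consequence of Rogawski's classification \cite{Rog1,Rog2}, whose meaning for these graphs is worked out by Evra, Feigon, Maurischat and Parzanchevski \cite{EFMP}. We recall the dictionary. An automorphic representation of the definite group $U(3)$ which is trivial at infinity and unramified at $p$, with Satake parameter $z$, contributes the eigenvalue $p^2(z+z^{-1})+p-1$. If it is one-dimensional then $z=p^2$, and if it lies in a nontempered $A$-packet then $z=-p$. In all other cases $|z|=1$, by the known cases of the Ramanujan conjecture (see \cite{Shin}). Representations of the second kind exist by the multiplicity formula in \cite{Rog2}. No further facts about automorphic forms are used.

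The construction occupies Section~\ref{sec_proof}, and has four steps.

\begin{enumerate}
\item Along a suitable sequence of levels, the dimension of $\Theta_q$ is a power of $|X_q|$ (lemma~\ref{dimension}). The eigenvalue $-r$ has order $p^3$, whereas the second eigenvalue of $T_q$ is $O(p^2)$. This is the origin of the exponent $3/2$.
\item We find $r$ random permutations of a fixed set $[J]$ whose sum always has a fixed eigenvector with eigenvalue $-\lambda$ (lemmas~\ref{mixing} and~\ref{perms}).
\item We show that a random rule for choosing neighbors can be realized by a finite graph, with a spectral error of order $\sqrt D$ (lemmas~\ref{matching}, \ref{realize} and~\ref{simple}).
\item We apply this to $J$ walkers on $X_q$ which are permuted after each step. The two negative eigenvalues combine to give $\lambda$. Because the permutations only exchange coordinates of $X_q^J$, their own large eigenvalues do not give large positive eigenvalues of the graph.
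\end{enumerate}

\section{Proof of Theorem~\ref{main}}\label{sec_proof}

Given $p$, fix $q$ with $\Theta_q\ne0$. We first raise the level, using the standard fact that congruence quotients have no small nontrivial representations.

\begin{lemma}\label{dimension}
Let $\ell\equiv1\pmod4$ be a prime not dividing $q$. Then $|X_{q\ell^2}|\le\ell^{16}|X_q|$ and $\dim\Theta_{q\ell^2}\ge\ell-1$.
\end{lemma}
\begin{proof}
Identify $H(\Q_\ell)$ with $\SL_3(\Q_\ell)$, and $H(\Z_\ell)$ with $K=\SL_3(\Z_\ell)$. The first claim holds because $|\SL_3(\Z/\ell^2)|\le\ell^{16}$.

Let $\Gamma'$ be the principal congruence subgroup of level $q$ in $H(\Z[1/p\ell])$. By strong approximation it is dense in $H(\Q_\ell)$, and also in $H(\Q_p)$. Consider the functions on $H(\Q_\ell)\times\{\text{points of the tree}\}$ which are invariant under the diagonal left action of $\Gamma'$ and sum to zero around every block. The group $H(\Q_\ell)$ acts on them by right translation. By density, the vectors fixed by $K$ form a copy of $\Theta_q$, and those fixed by the principal congruence subgroup $K(\ell^2)$ form a copy of $\Theta_{q\ell^2}$.

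Take $F\ne0$ fixed by $K$. If $F$ were fixed by $H(\Q_\ell)$, it would be a function on points invariant under a dense subgroup of $H(\Q_p)$. It would then be constant, and hence zero. Since $K$ is a maximal subgroup of $\SL_3(\Q_\ell)$, the stabilizer of $F$ is exactly $K$. For $a=\operatorname{diag}(\ell,1,\ell^{-1})$, the stabilizer $aKa^{-1}$ of $aF$ contains $K(\ell^2)$ but not $K$.

Thus $\SL_3(\Z/\ell^2)$ acts nontrivially on $\Theta_{q\ell^2}$. This group is generated by elementary matrices, so some elementary matrix $u$ has an eigenvalue $\zeta\neq1$, where $\zeta^{\ell^2}=1$. As $u$ is conjugate to $u^j$ for $1\le j<\ell$, it has the $\ell-1$ distinct eigenvalues $\zeta^j$.
\end{proof}

To obtain the eigenvalue $\lambda$ exactly, we need random lattice points with a prescribed distribution and a constant sum. Let $B=[-1,1]^e$. For $s\in\R^e$, the \textit{slice at $s$} is the set of $(y_1,\dots,y_4)\in B^4$ with sum $s$. Let $f$ be a positive continuous probability density on $B$ with mean $s/4\in\frac12B$. We call $f$ \textit{mixable} if there is a positive continuous symmetric function $w$ on $B^4$ such that the probability measure on the slice at $s$ with density proportional to $w$ has marginals $f$. This is a strict form of the complete mixability of \cite{WW}.

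\begin{lemma}\label{mixing}
Let $f$ be mixable. Let $L_n=n^{-1}L$ for a fixed lattice $L\subset\R^e$, or let $L_n=\R^e$ for all $n$, with Haar measure normalized to converge to Lebesgue measure. Let $f_n$ be continuous probability densities on $L_n\cap B$ with means $s_n/4$, where $s_n\in L_n$, and suppose that $\sup|f_n-f|\to0$ along some sequence of $n$. Then for all large $n$ in this sequence, $f_n$ is the marginal of a measure on the points of $L_n^4$ in the slice at $s_n$, whose density extends to a positive continuous symmetric function on $B^4$.
\end{lemma}
\begin{proof}
Let $w,s$ be as in the definition, so that $s_n\to s$. Choose $(y_1,\dots,y_4)\in L_n^4$ in the slice at $s_n$ with density proportional to $w$. Up to normalization, the density of $(y_1,y_2)$ is a Riemann sum or integral of $w$ over $y_3\in B\cap(s_n-y_1-y_2-B)$. It therefore converges uniformly to the corresponding density for the slice at $s$, which is continuous. In particular the density $g_n$ of $y_1$ converges uniformly to $f$.

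Multiplying the measure by $1+\sum_j\xi(y_j)$ changes its marginal to $g_n(1+M_n\xi)$, where
\[ M_n\xi(y)=\xi(y)+3\,\E[\xi(y_2)\mid y_1=y]. \]
The operator $M_n$ is self-adjoint in $L^2(g_n)$ and annihilates the coordinates of $y-s_n/4$. So it preserves the space $\mathcal C_n$ of continuous functions orthogonal to these coordinates. The function $f_n/g_n-1$ lies in $\mathcal C_n$ and tends to zero uniformly. Since $M_n-I$ is compact, by the Fredholm alternative it is enough to prove that $\|\xi\|_\infty=O(\|M_n\xi\|_\infty)$ on $\mathcal C_n$, uniformly for large $n$.

Suppose instead that $\xi_n\in\mathcal C_n$, $\|\xi_n\|_\infty=1$ and $\|M_n\xi_n\|_\infty\to0$ along a subsequence. The functions $\E[\xi_n(y_2)\mid y_1=y]$ are within $o(1)$ of a bounded equicontinuous family on $B$. Hence a further subsequence of the $\xi_n$ approaches a continuous function $\xi\ne0$ uniformly. This limit is orthogonal to the coordinates of $y-s/4$, and is annihilated by the limiting operator $M$. Then
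\[ \E\Big(\sum_j\xi(y_j)\Big)^2=4\langle\xi,M\xi\rangle=0, \]
so $\sum_j\xi(y_j)=0$ on the whole slice at $s$. Taking $y_3=y_4=s/2-y$ shows that $\xi(y+t)+\xi(y-t)=2\xi(y)$ for $y$ near $s/4$ and small $t$. Thus $\xi$ is affine near $s/4$. We also have $\xi(y)=-3\xi((s-y)/3)$ for all $y\in B$, and iterating this shows that $\xi$ is affine on $B$ with $\xi(s/4)=0$. The orthogonality now gives $\xi=0$, a contradiction.
\end{proof}

In dimension one, the uniform measure on the slice at $0$ has marginal $f_0(y)=\frac3{16}(3-y^2)$, with variance $v=3/10$. By lemma~\ref{mixing} with $L_n=\R$, there is an absolute constant $0<\varepsilon<1/4$ such that
\begin{equation}\label{tilt}
f_0(y)(1+ay/v)\ \text{ is mixable whenever } |a|\le\varepsilon.
\end{equation}
Products of mixable densities are mixable. This is why our constant $c$ will not depend on the degree of $\lambda$.

\begin{lemma}\label{perms}
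Let $\lambda$ be admissible, with conjugates $\theta_1=\lambda,\theta_2,\dots,\theta_e$. Let $r$ be a multiple of $4$ with $\mu\le\varepsilon r$. There are an integer $J$, linearly independent vectors $u_1,\dots,u_e\in\R^J$, and random permutations $\tau_1,\dots,\tau_r$ of $[J]$, whose joint law has rational probabilities, such that
\begin{enumerate}
\item[(a)] the quadruples $(\tau_{4t-3},\dots,\tau_{4t})$ are independent, and each $\tau_k$ has the same law as $\tau_k^{-1}$;
\item[(b)] $\sum_ku_i\circ\tau_k=-\theta_iu_i$ for every $i$ and every outcome;
\item[(c)] the operator $Cu=\E\sum_ku\circ\tau_k$ satisfies $\langle u,Cu\rangle\ge-\frac\lambda2\|u\|^2$ whenever $u\perp u_1,\dots,u_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
The real embeddings of $\Q(\lambda)$ make $\Z[\lambda]$ a lattice in $\R^e$, on which $\lambda$ acts as $\operatorname{diag}(\theta_i)$. Let $L_n=n^{-1}\Z[\lambda]$. All estimates below are uniform as $n\to\infty$ with $\lambda$ and $r$ fixed. Put $h=r/4$ and $x_i=-\theta_i/r$, and define
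\[ f(z)=\prod_if_0(z_i),\qquad k_0(z,z')=\prod_i(1+x_iz_iz_i'/v). \]
Let $Z=(L_n\cap B)\times\Z/h$. Since $\lambda L_n\subseteq L_n$, rounding in a basis of $L_n$ gives a function $s:Z\to L_n$ with
\begin{equation}\label{round}
\sum_{t\in\Z/h}s(z,t)=-\lambda z,\qquad s(z,t)=-\lambda z/h+O(1/n).
\end{equation}

\noindent\textbf{(1) A reversible kernel.} Choose a probability measure on $L_n\cap B$ with density $(1+o(1))f$ for which $1,z_1,\dots,z_e$ are exactly orthogonal. One is obtained by multiplying $f$ by $1$ plus a small combination of the functions $1$, $z_i$ and $z_iz_j$ $(i<j)$, because the Gram matrix of these functions has an invertible limit. Let $\nu$ be the product of this measure with the uniform measure on $\Z/h$.

In $L^2(\nu)$, let $K_0$ be the integral operator with kernel $k_0$, and let $P_0$ be the orthogonal projection onto the span of $1,z_1,\dots,z_e$. Define $\Phi$ on this span by $\Phi1=1$ and $\Phi z_i=s_i/4$. By \eqref{round} we have $P_0\Phi z_i=x_iz_i$, so $P_0\Phi P_0$ is self-adjoint. The operator $F=(\Phi-K_0)P_0$ has kernel $o(1)$, and
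\[ K=K_0+F+F^*-P_0F \]
is self-adjoint and agrees with $\Phi$ on the span. Its kernel $k=k_0+o(1)$ is symmetric and positive. For each $\zeta\in Z$, the measure $k(\zeta,\cdot)\nu$ is a probability measure under which $z$ has mean $s(\zeta)/4$.

\medskip
\noindent\textbf{(2) Exact sums.} For large $n$ and every $\zeta\in Z$, there are four random elements of $Z$, each with law $k(\zeta,\cdot)\nu$, whose $z$-coordinates always sum to $s(\zeta)$. To see this, note that it is enough to couple the $z$-coordinates. If this failed for a sequence of elements $\zeta$, we could assume that their $z$-coordinates converge to some $z^*$. The densities to be coupled would then converge uniformly to $f(\cdot)k_0(z^*,\cdot)$, which is mixable by \eqref{tilt}. This contradicts lemma~\ref{mixing}.

Choosing $\zeta_0$ with law $\nu$, we obtain a law $\pi$ for $(\zeta_0,\dots,\zeta_4)\in Z^5$ with three properties. The $z$-coordinates of $\zeta_1,\dots,\zeta_4$ sum to $s(\zeta_0)$. Each pair $(\zeta_0,\zeta_j)$ has a symmetric law. The law of $\zeta_0$ is invariant under shifts of $\Z/h$. These are rational linear conditions on $\pi$, so after an arbitrarily small perturbation we may assume that $\pi$ is rational. We keep the name $\nu$ for the law of $\zeta_0$. Each pair $(\zeta_0,\zeta_j)$ still has density $k_0+o(1)$ with respect to $\nu\times\nu$.

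\medskip
\noindent\textbf{(3) The permutations.} Choose $J$ with $J\pi$ integral. Label each $a\in[J]$ by an element $(z(a),t(a))$ of $Z$, so that the empirical law of the labels is $\nu$, and put $u_i(a)=z(a)_i$. These vectors are linearly independent for large $n$.

To choose the $t$-th quadruple, give $a$ the shifted label $\zeta(a)=(z(a),t(a)+t)$. Take a uniformly random quadruple of permutations $(\sigma_1,\dots,\sigma_4)$ for which the empirical law of
\[ (\zeta(a),\zeta(\sigma_1a),\dots,\zeta(\sigma_4a)),\qquad a\in[J], \]
is $\pi$. Such quadruples exist because all five marginals of $\pi$ equal $\nu$. We make these choices independently for $t=1,\dots,h$. Property (b) follows from \eqref{round}.

The law of $\sigma_j$ is invariant under multiplication on either side by permutations preserving $\zeta$. So it is uniform on the set of permutations with the prescribed numbers of pairs $(\zeta(a),\zeta(\sigma_ja))$, which is a single double coset. These numbers are symmetric, and (a) follows.

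The same description gives $\Pr(\tau_k(a)=b)=(k_0(z(a),z(b))+o(1))/J$. Use the uniform probability measure on $[J]$, and for $S\subseteq[e]$ put $x_S=\prod_{i\in S}x_i$ and $\psi_S=\prod_{i\in S}(u_i/\sqrt v)$. The Gram matrix of the $\psi_S$ tends to the identity, and
\[ \frac1r\langle u,Cu\rangle=\sum_Sx_S\langle u,\psi_S\rangle^2+o(\|u\|^2). \]
For $u$ as in (c), the terms with $|S|=1$ vanish. If $|S|\ge2$ and $x_S<0$, then some factor of $x_S$ lies in $[-\lambda/r,0)$, so $x_S\ge-\varepsilon\lambda/r$. As $\varepsilon<1/4$, this proves (c) for large $n$.
\end{proof}

Next we turn random neighborhoods into graphs. The following lemma adapts the method of \cite{MSS4,HPS}, including their use of exterior powers.

\begin{lemma}\label{matching}
Let every element of a finite set $V$ carry $D$ half-edges. Suppose that the half-edges are partitioned into classes, and that the classes are partitioned into pairs $\{\kappa,\bar\kappa\}$ with $|\kappa|=|\bar\kappa|$. Join each pair of classes by an independent uniformly random bijection. Let $A$ be the resulting multigraph and $\bar A$ its expectation. Then with positive probability
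\[ \lambda_1(A-\bar A)\le4\sqrt D+4. \]
\end{lemma}
\begin{proof}
Let $S$ be the incidence matrix with rows indexed by half-edges and columns by vertices, so that $S^TS=DI$. Let $\Pi$ be the permutation matrix of the matching, and let $R$ be the projection onto vectors which are constant on classes. The matrix $R\Pi=\Pi R$ does not depend on the matching, and equals $\E\Pi$. Thus
\[ A=S^T\Pi S,\qquad \bar A=S^TR\Pi S. \]
Put $\chi(x)=\E\det(xI-(A-\bar A))$.

\medskip
\noindent\textbf{(1) The roots of $\chi$.} The bijection between $\bar\kappa$ and $\kappa$ induces an isometry $O_\kappa$ between their spaces of vectors with sum zero. The matrix $(I-R)\Pi$ is made up of the blocks $O_\kappa$ and $O_\kappa^T$. Fix orthonormal bases of these spaces. By the Cauchy--Binet formula, the determinant defining $\chi$ is, as a function of one $O_\kappa$, a linear combination of products of two minors of $O_\kappa$.

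Minors are matrix coefficients of exterior powers. The exterior powers of the standard representation of the symmetric group are absolutely irreducible and pairwise inequivalent. The same holds for the group of signed permutation matrices. By Schur orthogonality, $\chi$ is therefore unchanged if each $O_\kappa$ is replaced by an independent uniformly random signed permutation matrix.

The principal submatrix of $SS^T$ on $\kappa$ has trace $|\kappa|$, and every real symmetric matrix is orthogonally similar to one with constant diagonal. So we may choose the bases with $|S^Tu|^2\le|\kappa|/(|\kappa|-1)\le2$ for every basis vector $u$. (Classes of size one contribute no basis vectors.) Conditional on the underlying permutations, the matrix replacing $A-\bar A$ is $\sum_i\sigma_i(a_ib_i^T+b_ia_i^T)$, where the $\sigma_i$ are independent uniform signs and
\[ |a_i|^2,|b_i|^2\le2,\qquad \sum_i(a_ia_i^T+b_ib_i^T)=S^T(I-R)S. \]
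Adding $DI$ gives $\sum_i(a_i+\sigma_ib_i)(a_i+\sigma_ib_i)^T+S^TRS$. Split the last term into small deterministic positive semidefinite matrices of rank one, and apply lemma~\ref{mss}(a) with $\eta=4$. After averaging over the permutations, we find that $\chi(x)>0$ for $x>4\sqrt D+4$.

\medskip
\noindent\textbf{(2) Choosing the matching.} Fix one matching $\Pi_0$. Then $\Pi$ has the law of $W\Pi_0W^T$, where $W$ is a uniformly random permutation matrix preserving the classes. Apply lemma~\ref{mss}(b) with
\[ M=(I-R)\Pi_0,\qquad M'=-t(I-SS^T/D),\qquad t>0. \]
The expected characteristic polynomial has no root above $1$. After division by $t^{(D-1)|V|}$, it converges locally uniformly to $D^{-|V|}\chi(Dx)$ as $t\to\infty$. So its largest root is at most $(4\sqrt D+4)/D+o(1)$. Compressing to the range of $S$ shows that
\[ \lambda_1(A-\bar A)\le D\,\lambda_1(M'+WMW^T). \]
There are only finitely many matchings, so the lemma follows on letting $t\to\infty$.
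\end{proof}

A \textit{rule} on a finite set $Y$ consists of a finite set $\Omega$ and, for each $(y,\omega)\in Y\times\Omega$, a list $y_1,\dots,y_D$ of elements of $Y$. We take $(y,\omega)$ uniformly at random, and put
\[ Q\varphi(y)=\E\Big[\sum_j\varphi(y_j)\Bigm|y\Big]. \]
Norms of functions on $Y$ and on vertex sets are now taken with respect to the uniform probability measure.

\begin{lemma}\label{realize}
Suppose that $Q$ is symmetric. Suppose also that $[D]$ is partitioned into sets $\beta$ of size $g$ such that the sublists $(y_j)_{j\in\beta}$ are independent given $y$, and
\begin{equation}\label{variance}
\E\Big(\sum_{j\in\beta}\varphi(y_j)\Big)^2\le8g\|\varphi\|^2
\end{equation}
for every $\beta$ and every $\varphi$ of mean zero. Then there is a $D$-regular multigraph $A$ on $V=Y\times\Omega\times\{0,1\}^D$ with the following properties. The neighbors of $(y,\omega,b)$ have first coordinates $y_1,\dots,y_D$, and every function $\psi$ on $V$ satisfies
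\[ \langle\psi,A\psi\rangle\le\langle\varphi,Q\varphi\rangle+(7\sqrt D+g+4)\|\psi\|^2,\qquad\text{where }\varphi=\E[\psi\mid y]. \]
\end{lemma}
\begin{proof}
Put the $j$-th half-edge of $(y,\omega,b)$ in the class $(y,y_j,b_j)$, and pair the class $(y,y',0)$ with $(y',y,1)$. Paired classes have equal size because $Q$ is symmetric. Choose $A$ by lemma~\ref{matching}, and keep the notation of its proof.

Regard $\varphi$ as a function on $V$, and write $\psi=\varphi+\psi'$. For every matching $A\varphi=\sum_j\varphi(y_j)$, so the same is true of $\bar A\varphi$. In particular $\langle\varphi,\bar A\varphi\rangle=\langle\varphi,Q\varphi\rangle$. By independence and \eqref{variance}, applied to $\varphi-\E\varphi$, we have $\E\operatorname{Var}(\bar A\varphi\mid y)\le8D\|\varphi\|^2$. Since $\E[\psi'\mid y]=0$, it follows that
\[ 2\langle\psi',\bar A\varphi\rangle\le2\sqrt{8D}\,\|\psi'\|\|\varphi\|\le3\sqrt D\,\|\psi\|^2. \]

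Give each half-edge mass $1/|V|$, and let $\xi=RS\psi'$. Then $\xi$ is constant on classes, so $S^T\xi=\sum_j\xi(y,y_j,b_j)$. Using independence between the sets $\beta$ and the Cauchy--Schwarz inequality within each, we get $\E\operatorname{Var}(S^T\xi\mid y)\le g\|\xi\|^2$. Hence
\[ \|\xi\|^2=\langle\psi',S^T\xi\rangle\le\sqrt g\,\|\psi'\|\|\xi\|, \]
and so $\langle\psi',\bar A\psi'\rangle=\langle\xi,\Pi\xi\rangle\le g\|\psi\|^2$. Adding these estimates to the bound of lemma~\ref{matching} completes the proof.
\end{proof}

\begin{lemma}\label{simple}
Let $A$ be a $D$-regular multigraph on $n$ vertices, with $D\ge2$. There is a simple $D$-regular graph on at most $4Dn$ vertices whose spectrum consists of that of $A$ together with eigenvalues at most $2\sqrt{D-1}$.
\end{lemma}
\begin{proof}
Write $A=A_++A_-$, with both terms symmetric, nonnegative and integral. We put the whole diagonal in $A_-$ and split every other entry as evenly as possible. The odd off-diagonal entries form a simple graph. By lemma~\ref{mss}(c), we can split them so that $\lambda_1(A_+-A_-)\le2\sqrt{D-1}$. The $D$-regular multigraph
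\[ \begin{pmatrix}A_+&A_-\\A_-&A_+\end{pmatrix} \]
has zero diagonal, and its spectrum is the union of those of $A$ and $A_+-A_-$. Each repetition of this step replaces the largest entry $a$ by $\lceil a/2\rceil$. After $\lceil\log_2D\rceil$ repetitions the graph is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{graphs}]
The hypothesis gives $\lambda\ge c^{-2}$. Take $c\le\varepsilon/80^{3/2}$ small enough that for every such $\lambda$ there is a prime $p\equiv3\pmod4$ with
\[ \lambda/80\le p^2\le\lambda/20. \]
Then $r=p^3+1$ is a multiple of $4$ with $\mu\le\varepsilon r$, and $D=pr$ satisfies $\lambda<D<\lambda^2/4$. Take $J$, the $u_i$, the $\tau_k$ and $C$ from lemma~\ref{perms}, and let $U$ be the span of the $u_i$.

For $\ell$ as in lemma~\ref{dimension}, write $X,T,\Theta$ for the objects of level $q\ell^2$, and put $P=T/D$. By lemma~\ref{unitary}, the eigenvalues of $T$ other than $D$ and $-r$ have absolute value at most $3p^2$. So on functions of mean zero, the spectrum of $P$ lies in $[-1/p,\,3/p^2]$, and $P$ has norm $1/p$.

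\medskip
\noindent\textbf{(1) The rule.} Let $Y=X^J$, and let $y=(y(a))_{a\in[J]}\in Y$. Choose $\tau_1,\dots,\tau_r$. Independently for each $k\in[r]$ and $a\in[J]$, follow one of the $r$ edges of the quotient of the tree from $y(a)$ to a block, uniformly at random. Put the other $p$ edges at that block in a uniformly random order, and let $x_{k,1}(a),\dots,x_{k,p}(a)$ be the points at their ends. The list of $y$ consists of the $D$ elements $y_{k,j}\in Y$ defined by
\[ y_{k,j}(\tau_k(a))=x_{k,j}(a). \]
After numbering the edges at each point and block, we can encode these choices by a uniform element of a set $\Omega$ whose size does not depend on $\ell$.

Let $R_\tau$ be the operator on functions on $Y$ induced by permuting coordinates by $\tau$. Then
\begin{equation}\label{Q}
Q=p\,P^{\otimes J}\sum_k\E R_{\tau_k}.
\end{equation}
The operator $P^{\otimes J}$ commutes with every $R_\tau$, and $\E R_{\tau_k}$ is symmetric by lemma~\ref{perms}(a). So $Q$ is symmetric.

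\medskip
\noindent\textbf{(2) Exact eigenvectors.} For $u\in\R^J$ and a function $f$ of mean zero on $X$, identify $u\otimes f$ with the function $y\mapsto\sum_au(a)f(y(a))$. If $f\in\Theta$, then $\sum_jf(x_{k,j}(a))=-f(y(a))$. By lemma~\ref{perms}(b), for every outcome of the rule,
\begin{equation}\label{exact}
\sum_{k,j}(u_i\otimes f)(y_{k,j})=-\sum_a\sum_ku_i(\tau_k(a))f(y(a))=\theta_i\,(u_i\otimes f)(y).
\end{equation}
Let $\mathcal E$ be the span of the constants and $U\otimes\Theta$.

\medskip
\noindent\textbf{(3) The remaining spectrum.} Split each factor of $L^2(X)^{\otimes J}$ into the constants and the functions of mean zero. Let $\mathcal H_t$ be the sum of the terms with exactly $t$ factors of the second kind. These spaces are orthogonal, and are invariant under $P^{\otimes J}$ and $Q$. For $t\ge2$, the norm of $P^{\otimes J}$ on $\mathcal H_t$ is at most $1/p^2$. By \eqref{Q}, the norm of $Q$ there is at most $D/p^2\le3p^2$.

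The space $\mathcal H_1$ is spanned by the functions $u\otimes f$, and $Q$ acts on it as $C\otimes T/r$. Since $\|C\|\le r$, its norm on the orthogonal complement of $\R^J\otimes\Theta$ in $\mathcal H_1$ is at most $3p^2$. On $U^\perp\otimes\Theta$ it acts as $-C\otimes I$, whose eigenvalues are at most $\lambda/2$ by lemma~\ref{perms}(c). Altogether,
\begin{equation}\label{gap}
\langle\varphi,Q\varphi\rangle\le\tfrac\lambda2\|\varphi\|^2\qquad\text{for all }\varphi\perp\mathcal E.
\end{equation}

\noindent\textbf{(4) The graph.} Partition the list into sublists of size $g=4p$, one for each quadruple of permutations. These are independent given $y$. To check \eqref{variance}, let $\varphi$ have mean zero and let $j\ne j'$. When $y$ is uniform, $x_{k,j}(a)$ and $x_{k,j'}(a)$ are the ends of two distinct random edges at a uniform block. So they are distributed as one step of the stationary walk $P$, independently for different $a$. Permuting the coordinates by $\tau_k$ does not change this joint law. The eigenvalues of $P^{\otimes J}$ on functions of mean zero are at most $3/p^2$, and therefore
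\[ \E\Big(\sum_j\varphi(y_{k,j})\Big)^2=p\|\varphi\|^2+p(p-1)\langle\varphi,P^{\otimes J}\varphi\rangle\le(p+3)\|\varphi\|^2\le2p\|\varphi\|^2. \]
For a sum over four values of $k$, the second moment is thus at most $32p\|\varphi\|^2=8g\|\varphi\|^2$.

Let $A$ be the multigraph given by lemma~\ref{realize}, and regard $\mathcal E$ as a space of functions on its vertices. By \eqref{exact} this space is invariant under $A$. The eigenvalues on it are $D$, with multiplicity one, and the $\theta_i$, each with multiplicity $\dim\Theta$. If $\psi\ne0$ is orthogonal to $\mathcal E$, then so is $\E[\psi\mid y]$. For $p\ge3$ we have $7\sqrt D+4p+4\le9p^2$, so \eqref{gap} gives
\[ \langle\psi,A\psi\rangle\le(\lambda/2+9p^2)\|\psi\|^2<\lambda\|\psi\|^2. \]
Hence $\lambda$ is the second eigenvalue of $A$, with multiplicity $\dim\Theta\ge\ell-1$.

Since $2\sqrt{D-1}<\lambda$, lemma~\ref{simple} gives a simple $D$-regular graph with the same second eigenvalue and multiplicity. It is connected because $\lambda<D$. Its order is at most $4D\,2^D|\Omega||X|^J=O_\lambda(\ell^{16J})$. For large $x$ there is a prime $\ell\equiv1\pmod4$ in $[x,2x]$, so the theorem holds with any $\delta<1/(16J)$.
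\end{proof}

It remains to return from graphs to lines.

{
\renewcommand{\thetheorem}{1}
\begin{theorem}
There is an absolute constant $c>0$ such that the following hold whenever $\lambda=(1-\alpha)/(2\alpha)$ is admissible.
\begin{enumerate}
\item[(i)] If $\mu\le c\lambda^{3/2}$, then $N_\alpha(d)\ge d+d^{\delta}$ for some $\delta=\delta(\alpha)>0$ and all large $d$.
\item[(ii)] If $\lambda<\mu\le\lambda^{3/2}$, then $N_\alpha(d)\le d+O_\alpha(d^{\,2-\log\mu/\log\lambda})$.
\item[(iii)] If $\mu>\lambda^{3/2}$, then $N_\alpha(d)=d+O_\alpha(1)$.
\end{enumerate}
\end{theorem}
\addtocounter{theorem}{-1}
}
\begin{proof}
For (i), let $d$ be large. Theorem~\ref{graphs} gives a $D$-regular graph on $n_0\le\sqrt d$ vertices with second eigenvalue $\lambda$ of multiplicity $m\ge d^\delta$, for some $\delta=\delta(\alpha)>0$. By lemma~\ref{mss}(c), it has a cover $G$ on $n=n_0\lfloor d/n_0\rfloor$ vertices with the same second eigenvalue and multiplicity. Add $t=d+m-n$ isolated vertices, noting that $1\le t\le2\sqrt d$. Let $A$ be the adjacency matrix of the result, and put $M=\lambda I-A+\frac12\one\one^T$.

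The vectors which are constant on $G$ and constant on the isolated vertices form a plane invariant under $M$. On its orthogonal complement $M=\lambda I-A$ is positive semidefinite, with nullity $m$. On the vector with entries $a/n$ on $G$ and $b/t$ elsewhere, the quadratic form of $M$ is
\[ -\frac{D-\lambda}{n}a^2+\frac\lambda tb^2+\frac12(a+b)^2\ge\Big(\frac\lambda t-\frac{2D}n\Big)b^2+\Big(\frac12-\frac{2D}n\Big)(a+b)^2\ge0. \]
So $M$ is positive semidefinite, of order $d+m$ and rank at most $d$. Lemma~\ref{lines} gives $N_\alpha(d)\ge d+m$.

In (ii) and (iii) we have $\mu>\lambda$. (In (iii) with $\lambda<1$, this holds because $\mu\ge1$.) Hence $-\mu$ is a conjugate of $\lambda$. Let $N=N_\alpha(d)$, and take a graph of bounded degree as in lemma~\ref{lines}. Since $\one\one^T$ has rank one, this graph has at most one eigenvalue larger than $\lambda$, and $\lambda$ has multiplicity at least $N-d-1$. Conjugate eigenvalues have equal multiplicities, so lemma~\ref{upper} applies. In case (iii) it gives $N-d=O(1)$. In case (ii) it gives $N-d=O(N^{2-\log\mu/\log\lambda})$. The exponent is less than $1$, so $N=O(d)$ and the stated bound follows.
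\end{proof}

\end{document}
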